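\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}

\title{Covering a manifold with Brownian motion\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
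Let $\CC_\eps$ be the time that Brownian motion needs to pass within distance
$\eps$ of every point of a closed Riemannian manifold of dimension $d\geq3$ and
volume $V$. Its leading order was found by Dembo, Peres and Rosen. We determine
its limit law: for explicit constants $\kappa$ and $K_d$ depending only on $d$,
\[
\kappa V^{-1}\eps^{d-2}\CC_\eps-d\log(1/\eps)-d\log\log(1/\eps)-\log(K_dV)
\]
converges, with all moments, to a standard Gumbel variable. This follows from a
theorem for arbitrary smooth elliptic diffusions, reversible or not, which says
that the last uncovered components form a Poisson process of independent random
polytopes.
\end{abstract}

\section{Introduction}

Let $X$ be a Brownian motion, with generator $\frac12\Delta$, on a smooth,
compact, connected Riemannian manifold $M$ without boundary. Write $d$ for the
dimension of $M$, $V$ for its volume and $\rho$ for its distance. If $X$ carries
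a brush of radius $\eps$, then the set left unpainted at time $t$ and the
\emph{cover time} are
\[
U_\eps(t)=\{x\in M:\rho(x,X[0,t])>\eps\},\qquad
\CC_\eps=\inf\{t:U_\eps(t)=\emptyset\}.
\]
In this article we find the limit law of $\CC_\eps$ as $\eps\to0$ when $d\geq3$.

Matthews \cite{Mat} computed the leading order of $\E\CC_\eps$ on spheres of
dimension at least three. Dembo, Peres and Rosen \cite{DPR} proved that
$\CC_\eps/(\eps^{2-d}\log(1/\eps))$ converges almost surely on every such $M$.
On the flat torus, Goodman and den Hollander \cite{GH} studied the large
deviations of $\CC_\eps$ and the geometry of the largest holes in the path. They
also discuss the problem of finer asymptotics, and covering problems of this
type are treated heuristically in Aldous' book \cite{Ald}. As far as we know,
neither the second term nor the fluctuations of $\CC_\eps$ have been established
for any manifold of dimension $d\geq3$.

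More is known about the neighbouring problems. Belius \cite{Bel} proved Gumbel
fluctuations for random walk on the discrete torus in dimension $d\geq3$, and
Berestycki, Hermon and Teyssier \cite{BHT} treated vertex transitive graphs. In
dimension two the leading order is due to Dembo, Peres, Rosen and Zeitouni
\cite{DPRZ}, and limit laws on the torus appear in the recent preprints
\cite{DRZ,Zhou}.

Let $\omega_d$ be the volume of the unit ball of $\R^d$, and set
\[
L=\log(1/\eps),\qquad \kappa=\frac{d(d-2)\omega_d}{2},\qquad
K_d=\omega_d\Bigl(\frac{(d-2)\,\omega_{d-1}}{2\omega_d}\Bigr)^d .
\]

\begin{theorem}\label{thm:bm}
Let $d\geq3$ and $\lambda=\kappa\eps^{d-2}/V$. For every starting point $z$ and
every $u\in\R$,
\[
\lim_{\eps\to0}\p_z\bigl[\lambda\CC_\eps-dL-d\log L-\log(K_dV)\leq u\bigr]
=\exp(-e^{-u}).
\]
All moments converge as well. In particular, with $\gamma_E$ Euler's constant,
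\[
\lambda\E_z\CC_\eps=dL+d\log L+\log(K_dV)+\gamma_E+o(1),\qquad
\lambda^2\var_z(\CC_\eps)\to\frac{\pi^2}{6}.
\]
\end{theorem}

For example, on the three-dimensional unit torus the variable
$2\pi\eps\CC_\eps-3L-3\log L-\log(9\pi/128)$ is asymptotically Gumbel. The term
$d\log L$ has no counterpart in Belius' theorem. It appears because the last
components of $U_\eps(t)$ have diameter of order $\eps/L$, so that there are
about $(L/\eps)^d$ places for them. The same effect occurs when a set is covered
by independent random balls; see Janson \cite{Jan} and Hall \cite{Hall}. The form
of Theorem~\ref{thm:bm} is the one suggested by those results and by the
heuristics mentioned above.

We obtain Theorem~\ref{thm:bm} from a description of the whole uncovered set,
valid for a larger class of processes. From now on $d\geq3$ and $X$ has generator
$\frac12\Delta+b$, where $b$ is any smooth vector field. Every smooth elliptic
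diffusion on $M$ has this form for a suitable metric. Let $\mu(dx)=m(x)\,dx$ be
the stationary distribution, where $dx$ is Riemannian volume. The density $m$ is
smooth and positive. Put
\begin{equation}\label{eq:def}
s(x)=\kappa\eps^{d-2}\,t\,m(x),\qquad
\Lambda_{\eps,t}(dx)=K_d\,(L/\eps)^d e^{-s(x)}\,dx,\qquad
\ell=\frac{\eps}{d(d-2)L}.
\end{equation}

We next describe the limiting shapes. Let $\sigma$ be the uniform probability
measure on the unit sphere $S^{d-1}$, let $\{(r_i,\theta_i)\}$ be a Poisson
process on $(0,\infty)\times S^{d-1}$ with intensity $dr\,\sigma(d\theta)$, and set
\[
Z=\{y\in\R^d:\langle y,\theta_i\rangle<r_i\text{ for all }i\}.
\]
This is the cell containing the origin in an isotropic Poisson hyperplane
tessellation. It is almost surely a bounded polytope. The mean of $1/|Z|$, where
$|Z|$ is the volume of $Z$, equals the number of cells per unit volume, and it is
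known \cite[Sections 10.3 and 10.4]{SW} that
\begin{equation}\label{eq:beta}
\beta:=\E\frac1{|Z|}=\omega_d\Bigl(\frac{\omega_{d-1}}{2d\,\omega_d}\Bigr)^d .
\end{equation}
Let $\CS$ be the space of Borel subsets of $\R^d$ of finite volume, modulo null
sets, with the metric $|S\triangle S'|$. The probability measure
$\Q(dS)=\beta^{-1}|S|^{-1}\p[Z\in dS]$ on $\CS$ is the law of the \emph{typical
cell}, seen from a uniformly chosen point inside it.

Identify each tangent space of $M$ with $\R^d$ by a measurable choice of
orthonormal frames. In each connected component $O$ of $U_\eps(t)$, choose a point
$x_O$ uniformly and independently, and let $S_O=\ell^{-1}\exp_{x_O}^{-1}(O)$. If
$O$ is not contained in the injectivity ball at $x_O$, put $S_O=\emptyset$.

\begin{theorem}\label{thm:main}
Let $\eps\to0$ along a sequence, with times $t=t(\eps)$ and arbitrary starting
points $z=z(\eps)$. Assume that $\Lambda_{\eps,t}$ converges weakly to a finite
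nonzero measure $\Lambda$. Then the pairs $(x_O,S_O)$ converge to a Poisson process
with intensity $\Lambda\otimes\Q$. That is, for every continuous
$g:M\times\CS\to[0,1]$,
\[
\E_z\prod_O\bigl(1-g(x_O,S_O)\bigr)\longrightarrow
\exp\Bigl(-\int g\,d(\Lambda\otimes\Q)\Bigr).
\]
In particular, the number of components of $U_\eps(t)$ is asymptotically Poisson
with mean $\Lambda(M)$.
\end{theorem}

\begin{corollary}\label{cor:diff}
Let $m_*=\min m$ and $\lambda=\kappa m_*\eps^{d-2}$, and define $t_\eps$ by
$\Lambda_{\eps,t_\eps}(M)=1$. From every starting point,
$\lambda(\CC_\eps-t_\eps)$ converges in law, with all moments, to a standard Gumbel
variable.
\end{corollary}

Thus the limit law does not depend on the drift, although the centring does. If,
for instance, the global minima of $m$ are nondegenerate, Laplace's method gives
$\lambda t_\eps=dL+\frac d2\log L+O(1)$. We also obtain the law of the radius of
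the largest ball missed by a Brownian path.

\begin{corollary}\label{cor:radius}
Let $b=0$, $r_t=\max_x\rho(x,X[0,t])$, $\tilde t=\kappa t/V$ and $p=d/(d-2)$. As
$t\to\infty$,
\[
\tilde t\,r_t^{d-2}-p\log\tilde t-(d-p)\log\log\tilde t
-\log\frac{K_dV}{(d-2)^dp^p}
\]
converges in law to a standard Gumbel variable.
\end{corollary}

Let us explain where the difficulty lies. Replacing $M$ by a net of mesh
$\delta\eps$ amounts to changing $\eps$ by a factor $1+O(\delta)$, and this can move
$\lambda\CC_\eps$ by an amount of order $\delta L$. The leading order survives such
an error, but the limit law requires $\delta\ll1/L$. At that resolution
neighbouring balls nearly coincide, and what matters is the small difference
between the rate of hitting their union and the rate of hitting one of them. We
therefore need these rates with relative error $o(1/L)$. We also need the
exponential approximation of the hitting times with relative error $o(1)$, at
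probabilities which are powers of $\eps$.

The form of our hitting estimate follows Miller's work on painting a graph with two random walks
\cite{Mil}. To capture the cancellation in a variance, he computes the
Radon--Nikodym derivative, with respect to the stationary measure, of the position
of a walk conditioned not to have hit two sites $x,y$. A time reversal shows that
its value at $z$ is close to $1-(f(x,z)-\bar f)-(f(y,z)-\bar f)$, where $f$ is a
hitting probability and $\bar f$ is its spatial average
\cite[Theorem 4.1]{Mil}. We prove a continuum version for a union $A$ of small
balls: the derivative is, up to a small error, one minus the \emph{centred} Green
potential of a measure on $A$. Both of the estimates we need are read off from this
function. It vanishes on $A$, which identifies the hitting rate up to a relative
error that is a power of $\eps$. It is close to one in $L^1$, which gives the
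exponential law far into the tail. Neither step uses reversibility.

\subsection*{Outline}
Section~\ref{sec:deduce} derives Theorem~\ref{thm:bm} and the two corollaries from
Theorem~\ref{thm:main} and a tail bound. Section~\ref{sec:prelim} contains estimates
for the Green's function and for capacities. The Radon--Nikodym derivative is
computed in Section~\ref{sec:rn}. In Section~\ref{sec:set} we prove the tail bound
and Theorem~\ref{thm:main}. Section~\ref{sec:questions} lists some open problems.

\section{Proof of Theorem \ref{thm:bm} and Corollaries \ref{cor:diff} and
\ref{cor:radius}}\label{sec:deduce}

Throughout, $\eps$ is small and $\lambda=\kappa m_*\eps^{d-2}$, so that
$\min s=\lambda t$. We write $|\Lambda|$ for the total mass of a measure $\Lambda$.
The positive constants $c,C$ may change from line to line. They do not depend on
$\eps$, $t$ or the starting point.

\begin{lemma}\label{lem:lambda}
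\begin{enumerate}
\item[(i)] If $\lambda t\leq2dL$, the density of $\Lambda_{\eps,t}$ is at most
$CL^d|\Lambda_{\eps,t}|$. Moreover, for $|\eta|\leq2$,
\begin{equation}\label{eq:shift}
\frac{d\Lambda_{\eps+\eta\ell,t}}{d\Lambda_{\eps,t}}(x)
=\exp\Bigl(-\eta\,\frac{s(x)}{dL}+O(1/L)\Bigr).
\end{equation}
\item[(ii)] Suppose $|\Lambda_{\eps,t}|$ stays in a compact subset of $(0,\infty)$,
and let $M_\eps=\{x:s(x)\leq dL+\sqrt L\}$. Then $\lambda t=dL+O(\log L)$,
$\Lambda_{\eps,t}(M\setminus M_\eps)\to0$, and $s/(dL)\to1$ uniformly on $M_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximum of the density is $K_d(L/\eps)^de^{-\lambda t}$, so
$|\Lambda_{\eps,t}|\leq CL^d\eps^{-d}e^{-\lambda t}$ for all $t$. If
$\lambda t\leq2dL$, then $s$ is $CL$-Lipschitz. The density is then comparable to its
maximum on a ball of radius $1/L$, whence
$|\Lambda_{\eps,t}|\geq c\,\eps^{-d}e^{-\lambda t}$. This proves the first claim of
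(i), and \eqref{eq:shift} follows from
$(1+\eta\ell/\eps)^{d-2}=1+\eta/(dL)+O(L^{-2})$.

In (ii), the upper bound on the mass gives $\lambda t\leq dL+d\log L+C$. The lower
bound then applies and gives $\lambda t\geq dL-C$. Finally,
$\Lambda_{\eps,t}(M\setminus M_\eps)\leq CL^de^{-\sqrt L}$.
\end{proof}

For the convergence of moments we use the following estimate, proved in
Section~\ref{sec:variance}.

\begin{proposition}\label{prop:tails}
If $L\leq\lambda t\leq2dL$, then for every $z$,
\[
\p_z[U_\eps(t)\neq\emptyset]\leq C|\Lambda_{\eps,t}|,\qquad
\p_z[U_\eps(t)=\emptyset]\leq\frac{C}{|\Lambda_{\eps,t}|}+C\eps^c .
\]
\end{proposition}

\begin{proof}[Proof of Corollary \ref{cor:diff}]
Fix $u$ and let $t=t_\eps+u/\lambda$. Then
\begin{equation}\label{eq:timeshift}
\Lambda_{\eps,t}(dx)=e^{-u\,m(x)/m_*}\Lambda_{\eps,t_\eps}(dx).
\end{equation}
By Lemma~\ref{lem:lambda}(ii), all but $o(1)$ of the mass of $\Lambda_{\eps,t_\eps}$
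lies in a set on which $m/m_*\to1$ uniformly. Hence $|\Lambda_{\eps,t}|\to e^{-u}$.
Since $M$ is compact, every sequence $\eps\to0$ has a subsequence along which
$\Lambda_{\eps,t}$ converges weakly. Theorem~\ref{thm:main} with $g=1$ now gives
\[
\p_z[\CC_\eps\leq t]=\p_z[U_\eps(t)=\emptyset]\to\exp(-e^{-u}).
\]

Let $Y=\lambda(\CC_\eps-t_\eps)$. It remains to show that
$\p_z[|Y|>u]\leq Ce^{-cu}$ for all $u\geq0$. For $u\leq L$ this follows from
Proposition~\ref{prop:tails}: by \eqref{eq:timeshift}, the total mass is at most
$e^{-u}$ at time $t_\eps+u/\lambda$ and at least $e^u$ at time $t_\eps-u/\lambda$.
Since $Y\geq-2dL$, the bound on the lower tail extends to all $u$ after decreasing
$c$. For the upper tail let $t'=t_\eps+L/\lambda\leq2dL/\lambda$. We have
$\sup_z\p_z[\CC_\eps>t']\leq e^{-L/2}$, so the Markov property gives
$\p_z[\CC_\eps>jt']\leq e^{-jL/2}$ for integers $j\geq1$. For $u\geq L$, the choice
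$j=\max(1,\lfloor u/(2dL)\rfloor)$ yields $\p_z[Y>u]\leq e^{-u/(8d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bm}]
Here $m=1/V$, so $\lambda t_\eps=dL+d\log L+\log(K_dV)$. The Gumbel law has mean
$\gamma_E$ and variance $\pi^2/6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radius}]
Fix $u$ and set
\[
y=p\log\tilde t+(d-p)\log\log\tilde t+\log\frac{K_dV}{(d-2)^dp^p}+u,\qquad
\eps=(y/\tilde t)^{1/(d-2)}.
\]
Then $\{\tilde t\,r_t^{d-2}\leq y\}=\{U_\eps(t)=\emptyset\}$ and $s\equiv y$. Also
$L\sim(\log\tilde t)/(d-2)$ and $\eps^{-d}\sim\tilde t^{\,p}(p\log\tilde t)^{-p}$. Thus
$\Lambda_{\eps,t}\to e^{-u}V^{-1}dx$, and Theorem~\ref{thm:main} applies with $g=1$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $B(x,r)$ for a closed ball in $M$, and $B_r$ for the closed ball of radius
$r$ about the origin of $\R^d$. Let $p_t(x,y)$ be the transition density of $X$ with
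respect to volume. The time reversal of $X$ with respect to $\mu$ is the diffusion with
drift $-b+\nabla\log m$. Its law is denoted by $\hat\p$, and its density satisfies
$\hat p_t(y,z)/m(z)=p_t(z,y)/m(y)$.

For small $r$ and $a,a'\in B_r$ we have, uniformly in $x$,
\begin{equation}\label{eq:normal}
\rho(\exp_xa,\exp_xa')=(1+O(r^2))\,|a-a'|,
\end{equation}
and the Jacobian of $\exp_x$ on $B_r$ is $1+O(r^2)$. For a finite set $F\subset\R^d$
containing $0$, the definition of $Z$ gives
\begin{equation}\label{eq:w}
\p[F\subset Z]=e^{-w(F)},\qquad
w(F)=\int\max_{y\in F}\langle y,\theta\rangle\,\sigma(d\theta).
\end{equation}
The constants in \eqref{eq:def} and \eqref{eq:beta} are related by
\begin{equation}\label{eq:Lambda}
\Lambda_{\eps,t}(dx)=\beta\,\ell^{-d}e^{-s(x)}\,dx .
\end{equation}

\subsection{Elementary estimates}
We use two standard facts about the heat kernel. With $\rho=\rho(x,y)$,
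\begin{align}
|p_t(x,y)/m(y)-1|&\leq Ce^{-ct} &&(t\geq1),\label{eq:mix}\\
\bigl|p_t(x,y)-(2\pi t)^{-d/2}e^{-\rho^2/2t}\bigr|
&\leq C\bigl(1+t^{(1-d)/2}e^{-\rho^2/4t}\bigr) &&(t\leq1).\label{eq:heat}
\end{align}
The first is Doeblin's theorem. The second follows from the short-time expansion
\cite[Section 2.5]{BGV}: up to a bounded error, $p_t$ is the Gaussian kernel multiplied
by a cutoff near the diagonal and by a finite sum $\sum_it^i\Phi_i(x,y)$, where the
$\Phi_i$ are smooth and $\Phi_0(x,x)=1$.

Define the \emph{centred Green's function}
\[
G(x,y)=\int_0^\infty\Bigl(\frac{p_t(x,y)}{m(y)}-1\Bigr)dt .
\]
It has $\mu$-mean zero in each variable. The Gaussian kernel integrates over
$t\in(0,\infty)$ to $\kappa^{-1}\rho^{2-d}$. Integrating \eqref{eq:mix} and
\eqref{eq:heat}, and using $t^{(1-d)/2}\leq t^{1/4-d/2}$ for $t\leq1$, we obtain
\begin{equation}\label{eq:green}
G(x,y)=\frac{1+O(\rho^{1/2})}{\kappa\,m(y)\,\rho^{d-2}},\qquad
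G\geq-C,\qquad \sup_y\int|G(x,y)|\,\mu(dx)\leq C .
\end{equation}

We also need some Newtonian potential theory; see \cite{PS}. Let $K\subset\R^d$ be a
finite union of smooth compact domains. Its equilibrium measure $e_K$ is carried by
$\partial K$ and has mass $\capa(K)$. The potential
$\phi_K(x)=\kappa^{-1}\int|x-y|^{2-d}e_K(dy)$ is the probability that Brownian motion
from $x$ hits $K$, and it equals $1$ everywhere on $K$. In this normalization
$\capa(B_r)=\kappa r^{d-2}$. The number $1/\capa(K)$ is the least energy, for the kernel
$\kappa^{-1}|x-y|^{2-d}$, of a probability measure on $K$. By Fubini's theorem,
\begin{equation}\label{eq:sweep}
\capa(K)=\int\phi_K\,de_{K'}\qquad\text{if }K\subset K'.
\end{equation}
For a finite nonempty set $F\subset\R^d$, let $\chi(F)=\capa(F+B_1)/\kappa$. This lies
between $1$ and the cardinality of $F$. Part (iii) below is a case of Hadamard's
variational formula for capacity (compare \cite{Jer}). We prove it because our sets are
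neither smooth nor convex.

\begin{lemma}\label{lem:cap}
\begin{enumerate}
\item[(i)] If $r\leq r'$, then $\capa(F+B_{r'})\leq(r'/r)^{d-2}\capa(F+B_r)$.
\item[(ii)] $\chi(F)\geq1+c\min(\diam F,1)$, with $c$ depending only on $d$.
\item[(iii)] Fix $R$. As $\delta\downarrow0$, uniformly over finite $F$ with
$0\in F\subset B_R$,
\[
\chi(\delta F)=1+(d-2)\,\delta\,w(F)+o(\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $F+B_{r'}$ we have $\phi_{F+B_r}\geq(r/r')^{d-2}$, as one sees by considering the
nearest ball only. Apply \eqref{eq:sweep}.

(ii) By monotonicity we may assume $F=\{0,y\}$. Test the energy with the average of the
uniform measures on the two unit spheres. This gives $\chi(F)\geq2/(1+I)\geq1+(1-I)/2$,
where
\[
I=\int\min(1,|y+\theta|^{2-d})\,\sigma(d\theta).
\]
On the spherical cap $\{\langle\theta,y\rangle\geq|y|/2\}$ we have
$|y+\theta|^2\geq1+|y|$. Hence $1-I\geq c\min(|y|,1)$.

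(iii) Let $K=\delta F+B_1$, which contains $B_1$. By \eqref{eq:sweep},
\begin{equation}\label{eq:capdiff}
\capa(K)-\kappa=\int(1-|y|^{2-d})\,e_K(dy).
\end{equation}
For small $\delta$, each of the balls forming $K$ contains $0$ in its interior. So $K$ is
star-shaped, and its radial function is the maximum of theirs. Thus $y\in\partial K$ and
$\theta=y/|y|$ satisfy
\[
|y|=1+\delta\max_{a\in F}\langle a,\theta\rangle+O(\delta^2).
\]
The integrand in \eqref{eq:capdiff} is therefore
$(d-2)\delta\max_{a\in F}\langle a,\theta\rangle+O(\delta^2)$. These maxima are uniformly
bounded and uniformly Lipschitz in $\theta$, so it suffices to show that
$e_K\to\kappa\sigma$ weakly along any sequence of pairs $(\delta,F)$ with $\delta\to0$.

The masses are bounded. Any limit point $e$ is carried by $S^{d-1}$ and satisfies
$\int|x-y|^{2-d}e(dy)=\kappa$ for $|x|<1$. The operator
$1+\frac2{d-2}\,x\cdot\nabla_x$ turns $|x-y|^{2-d}$ into the Poisson kernel
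$(1-|x|^2)/|x-y|^d$. Hence the Poisson integral of $e$ is the constant $\kappa$, and
$e=\kappa\sigma$.
\end{proof}

\section{The Radon--Nikodym derivative}\label{sec:rn}

Fix $n\geq1$ and $\gamma\in(0,\frac12]$, on which constants may now depend, and let
$D=\eps^{1-\gamma}$. Let $F\subset M$ be a nonempty set of at most $n$ points. Join two of
its points if they are within distance $D$, and call the resulting connected classes
$F_1,\dots,F_j$ the \emph{groups} of $F$. Choose $x_i\in F_i$ and set
$F_i'=\eps^{-1}\exp_{x_i}^{-1}F_i$. Finally, let
\[
A=\bigcup_{x\in F}B(x,\eps),\qquad \tau=\inf\{t\geq0:X_t\in A\},\qquad
H=\E_\mu\tau,\qquad h(z)=\frac{\E_z\tau}{H}.
\]
The expectations are bounded in $z$ because $p_1$ is positive. Note that
$\{F\subset U_\eps(t)\}=\{\tau>t\}$. The aim of this section is the following estimate.

\begin{theorem}\label{thm:rn}
Uniformly in $F$, in $z\in M$ and in $t\geq1$ with $\lambda t\leq3dL$,
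\[
\p_z[F\subset U_\eps(t)]=\bigl(h(z)+O(\eps^{\gamma/3})\bigr)
\exp\Bigl(-\sum_{i=1}^js(x_i)\,\chi(F_i')\Bigr).
\]
Moreover, $h\leq1+O(\eps^\gamma)$ on $M$, and $h(z)=1+O(\eps^\gamma)$ if
$\rho(z,F)\geq D$.
\end{theorem}

Reversing time on $[0,t]$ shows that, for bounded $f$,
\begin{equation}\label{eq:reverse}
\hat\E_\mu[f(X_t);\tau>t]=\int f(z)\,\p_z[\tau>t]\,\mu(dz).
\end{equation}
So Theorem~\ref{thm:rn} says in particular that the position of the reversed diffusion,
conditioned to have avoided $A$, has density $h+o(1)$ with respect to $\mu$. We prove the
theorem in three lemmas. The first writes $h$ as one minus a centred potential. For finite
Markov chains, identities of this kind are classical \cite[Chapter 2]{AF}.

\begin{lemma}\label{lem:h}
Let $\xi$ be the law of $X_\tau$ under $\hat\p_\mu$. For every $z\in M$,
\begin{equation}\label{eq:h}
h(z)=1-\frac1H\int G(z,y)\,\xi(dy).
\end{equation}
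In particular,
\begin{equation}\label{eq:hbounds}
0\leq h\leq1+\frac CH,\qquad \int|h-1|\,d\mu\leq\frac CH .
\end{equation}
\end{lemma}

\begin{proof}
Let $f$ be continuous with $\int f\,d\mu=0$, and put
\[
v(y)=\int_0^\infty\hat\E_yf(X_t)\,dt=\int f(z)G(z,y)\,\mu(dz).
\]
This function is continuous and has $\mu$-mean zero, and $v(X_t)+\int_0^tf(X_r)\,dr$ is a
martingale under $\hat\p_\mu$. Optional stopping gives
\[
\hat\E_\mu\int_0^\tau f(X_t)\,dt=-\int v\,d\xi .
\]
By \eqref{eq:reverse}, the left side equals $\int f(z)\,\E_z\tau\,\mu(dz)$. As $f$ was
arbitrary, the function $\E_z\tau+\int G(z,y)\,\xi(dy)$ is almost everywhere equal to its
$\mu$-mean, which is $H$.

To pass to every $z$, apply the semigroup of $X$ at a time $r>0$. With
$\tau_r=\inf\{t\geq r:X_t\in A\}$, we get
\[
\E_z[\tau_r-r]+\int\!\!\int_r^\infty\Bigl(\frac{p_t(z,y)}{m(y)}-1\Bigr)dt\,\xi(dy)=H
\qquad\text{for all }z.
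\]
If $z\in A$, then $\liminf_{t\to0}\p_z[X_t\in A]>0$ by \eqref{eq:heat}. By Blumenthal's
zero--one law, every point of $A$ is regular for $A$. Hence $\tau_r\downarrow\tau$ almost
surely from every starting point. Letting $r\downarrow0$, with dominated convergence in the
first term and monotone convergence in the second, proves \eqref{eq:h}. The bounds
\eqref{eq:hbounds} follow from \eqref{eq:green}.
\end{proof}

Since $h$ vanishes on $A$, the identity \eqref{eq:h} determines $H$ without any further
knowledge of $\xi$.

\begin{lemma}\label{lem:rate}
We have
\[
\frac1H=\bigl(1+O(\eps^{\gamma/2})\bigr)\,\kappa\eps^{d-2}\sum_{i=1}^jm(x_i)\chi(F_i').
\]
In particular, $c\,\eps^{2-d}\leq H\leq C\eps^{2-d}$.
\end{lemma}

\begin{proof}
Let $A_i$ be the union of the balls centred in $F_i$, so that $A_i\subset B(x_i,nD)$, and
let $\tilde A_i=\exp_{x_i}^{-1}A_i$. By \eqref{eq:normal}, $\tilde A_i$ lies between the two
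sets $\eps F_i'+B_{\eps(1\pm CD^2)}$. Lemma~\ref{lem:cap}(i) gives
\begin{equation}\label{eq:capA}
\capa(\tilde A_i)=(1+O(D^2))\,\kappa\eps^{d-2}\chi(F_i').
\end{equation}
Let $\nu_i$ be the image of $m(x_i)\,e_{\tilde A_i}$ under $\exp_{x_i}$, and let
$\nu=\sum_i\nu_i$. If $y\in A_i$, then \eqref{eq:normal}, \eqref{eq:green} and the fact that
$\phi_{\tilde A_i}=1$ on $\tilde A_i$ give
\[
\int G(z,y)\,\nu_i(dz)=1+O(D^{1/2}).
\]
If $y\in A\setminus A_i$, then $\rho(y,A_i)\geq D/2$, so the same integral is
$O((\eps/D)^{d-2})$. Both errors are $O(\eps^{\gamma/2})$, and therefore
$\int G(z,y)\,\nu(dz)=1+O(\eps^{\gamma/2})$ for all $y\in A$. On the other hand,
\eqref{eq:h} says that $\int G(z,y)\,\xi(dy)=H$ for all $z\in A$. Both $\nu$ and $\xi$ are
carried by $A$, so
\[
H\,\nu(A)=\iint G(z,y)\,\nu(dz)\,\xi(dy)=1+O(\eps^{\gamma/2}).
\]
Together with \eqref{eq:capA}, this proves the lemma.
\end{proof}

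The last lemma is the exponential approximation. For reversible chains, estimates of this
strength are due to Aldous and Brown \cite{AB}. Here we deduce it from \eqref{eq:hbounds}.

\begin{lemma}\label{lem:exp}
For $1\leq t\leq H^{3/2}$ and $z\in M$,
\[
\p_z[\tau>t]=e^{-t/H}\bigl(h(z)+O(H^{-1/2})\bigr).
\]
\end{lemma}

\begin{proof}
Let $q(t)=\p_z[\tau>t]$ and $\bar q(t)=\E_z[h(X_t);\tau>t]$. By the Markov property,
$\bar q(t)=H^{-1}\int_t^\infty q(r)\,dr$. Consequently,
\begin{equation}\label{eq:ode}
e^{t/H}\bar q(t)=h(z)+\frac1H\int_0^te^{r/H}\bigl(\bar q(r)-q(r)\bigr)\,dr .
\end{equation}
For $r\geq1$, the Markov property at time $r-1$, together with \eqref{eq:mix} and
\eqref{eq:hbounds}, gives
\begin{equation}\label{eq:qq}
|\bar q(r)-q(r)|\leq\E_z\bigl[|h-1|(X_r);\tau>r-1\bigr]\leq\frac CH\,q(r-1).
\end{equation}
Let $\Gamma=\sup\{e^{t/H}q(t):0\leq t\leq H^{3/2}\}$, which is finite. The integrand in
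\eqref{eq:ode} is $O(1)$ for $r\leq1$ and $O(\Gamma/H)$ for $1\leq r\leq H^{3/2}$. Using
\eqref{eq:qq} once more at $r=t$, we find
\[
|e^{t/H}q(t)-h(z)|\leq C(1+\Gamma)H^{-1/2}\qquad(1\leq t\leq H^{3/2}).
\]
It follows that $\Gamma\leq C+C\Gamma H^{-1/2}$. Since $H\to\infty$, we conclude that
$\Gamma\leq C$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rn}]
In the stated range, $t\leq CHL\leq H^{3/2}$. By Lemma~\ref{lem:rate},
\[
t/H=\sum_is(x_i)\chi(F_i')+O(L\eps^{\gamma/2}).
\]
Insert this into Lemma~\ref{lem:exp}. The upper bound on $h$ is in \eqref{eq:hbounds}. If
$\rho(z,F)\geq D$, then \eqref{eq:h} and \eqref{eq:green} give
$|h(z)-1|\leq CD^{2-d}/H\leq C\eps^\gamma$.
\end{proof}

\section{The uncovered set}\label{sec:set}

Write $U=U_\eps(t)$. Theorem~\ref{thm:rn} gives the probability that $U$ contains a given
finite set, and we must convert this into information about the components of $U$. We first
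show that nearby uncovered points are typically within distance $O(\ell)$ of each other. We
then represent each clump of uncovered points by one point of an independent Poisson sample.
This is a way to implement the harmonic mean formula of the Poisson clumping heuristic
\cite{Ald}. Finally, we vary the radius $\eps$ to show that no clump is missed and that every
clump is connected.

\subsection{The variance}\label{sec:variance}

\begin{lemma}\label{lem:group}
Fix $k\geq2$, and let $\gamma$ be small enough in terms of $k$ and $d$. Write
$F=\{x_1,\dots,x_k\}$ and $F'=\eps^{-1}\exp_{x_1}^{-1}F$. If $\lambda t\geq L$, then for all
$x_1\in M$ and $R\geq0$,
\[
\ell^{-d(k-1)}\int\one_{\{R\ell\leq\diam F\leq kD\}}\,e^{-s(x_1)(\chi(F')-1)}\,
dx_2\cdots dx_k\leq Ce^{-cR}+C\eps^c ,
\]
where $c$ and $C$ do not depend on $R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cap}(ii) and \eqref{eq:normal}, there is $c_0=c_0(d)>0$ such that
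\[
s(x_1)(\chi(F')-1)\geq c_0L\min(\diam F/\eps,1).
\]
The tuples with $\diam F\leq(i+1)\ell$ have measure at most $C((i+1)\ell)^{d(k-1)}$. Hence
those with $R\ell\leq\diam F\leq\eps$ contribute at most
$C\sum_{i\geq\lfloor R\rfloor}(i+1)^{d(k-1)}e^{-ci}$, which is bounded by $Ce^{-cR}$ after a
change of constants. The others contribute at most $C(D/\ell)^{d(k-1)}\eps^{c_0}$. This is
$O(\eps^{c_0/2})$ if $\gamma dk\leq c_0/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tails}]
Fix $\gamma$ as in Lemma~\ref{lem:group} with $k=2$, and let $W=\beta\ell^{-d}\vol(U)$. By
Lemma~\ref{lem:lambda}(i), the ball $B(z,D)$ carries a fraction $O(L^dD^d)$ of the mass of
$\Lambda_{\eps,t}$. Theorem~\ref{thm:rn} and \eqref{eq:Lambda} therefore give
\[
\E_zW=(1+O(\eps^c))\,|\Lambda_{\eps,t}|.
\]
In $\E_zW^2$, pairs at distance greater than $D$ contribute at most
$(1+O(\eps^c))|\Lambda_{\eps,t}|^2$, by Theorem~\ref{thm:rn}. The remaining pairs contribute at
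most $C|\Lambda_{\eps,t}|$, by Theorem~\ref{thm:rn} and Lemma~\ref{lem:group} with $R=0$. Thus
\[
\var_z(W)\leq C|\Lambda_{\eps,t}|+C\eps^c|\Lambda_{\eps,t}|^2,
\]
and Chebyshev's inequality gives the second assertion.

If $U\neq\emptyset$, then $U_{\eps-\ell}(t)$ contains a ball of radius $\ell$. By Markov's
inequality, Theorem~\ref{thm:rn} at radius $\eps-\ell$, and \eqref{eq:shift},
\[
\p_z[U\neq\emptyset]\leq C\ell^{-d}\,\E_z\vol(U_{\eps-\ell}(t))
\leq C|\Lambda_{\eps-\ell,t}|\leq C|\Lambda_{\eps,t}| .\qedhere
\]
\end{proof}

\subsection{Sampling the clumps}
For the rest of the section we assume the hypotheses of Theorem~\ref{thm:main}. For $R>0$ and
$x\in M$, let
\[
S^R_x=\{a\in B_R:\exp_x(\ell a)\in U\}.
\]

\begin{lemma}\label{lem:local}
Fix $k$, $R$ and $\gamma$. Let $x_1,\dots,x_k\in M_\eps$, depending on $\eps$, be at distance
at least $2D$ from each other and from $z$. Then
\[
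\p_z[x_1,\dots,x_k\in U]=(1+o(1))\prod_ie^{-s(x_i)} .
\]
Conditionally on this event, $(S^R_{x_1},\dots,S^R_{x_k})$ converges in law in $\CS^k$ to $k$
independent copies of $Z\cap B_R$.
\end{lemma}

\begin{proof}
The first claim is a case of Theorem~\ref{thm:rn}. Let $E_1,\dots,E_k\subset B_R$ be finite
sets containing $0$. For small $\eps$, the sets $\exp_{x_i}(\ell E_i)$ are the groups of their
union. By Lemma~\ref{lem:cap}(iii) with $\delta=\ell/\eps$, and Lemma~\ref{lem:lambda}(ii),
\[
s(x_i)\bigl(\chi(\delta E_i)-1\bigr)=\frac{s(x_i)}{dL}\bigl(w(E_i)+o(1)\bigr)\to w(E_i).
\]
Theorem~\ref{thm:rn} and \eqref{eq:w} now show that the conditional probability that
$E_i\subset S^R_{x_i}$ for all $i$ tends to $\prod_i\p[E_i\subset Z]$.

By dominated convergence, all joint moments of the integrals $\int_{S^R_{x_i}}\varphi$, for
$\varphi\in L^2(B_R)$, converge to those of the claimed limit. The set
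$\{f\in L^2(B_R):0\leq f\leq1\}$ is compact and metrizable in the weak topology. By the
Stone--Weierstrass theorem, the indicator functions therefore converge jointly in law for that
topology. By Skorokhod's representation we may assume that they converge almost surely. Weak
convergence of $\one_{S_n}$ to an indicator $\one_S$ implies
$|S_n\triangle S|=|S_n|+|S|-2\int_S\one_{S_n}\to0$, so the convergence holds in $\CS^k$.
\end{proof}

Let $\CP$ be a Poisson process on $M\times[0,\infty)$ with intensity $\ell^{-d}dx\,dr$,
independent of $X$. We regard the second coordinate as a label. Fix $T>0$, and call the points
with label at most $T$ \emph{sample points}. A sample point $x\in U$ is a \emph{leader} of $U$
if no point of $\CP$ in $U\cap B(x,R\ell)$ has a smaller label. Distinct leaders are more than
$R\ell$ apart. For continuous $g:M\times\CS\to[0,1]$, set
\[
\psi(v)=\int_0^Te^{-rv}\,dr,\qquad
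I_T(g)=\frac1\beta\int\E\bigl[g(x,Z)\,\psi(|Z|)\bigr]\,\Lambda(dx).
\]
Since $\psi(v)\uparrow1/v$ as $T\to\infty$, we have
\begin{equation}\label{eq:IT}
I_T(g)\uparrow\int g\,d(\Lambda\otimes\Q)\leq|\Lambda| .
\end{equation}

\begin{lemma}\label{lem:leaders}
Let $J_k=\E_z\sum\prod_{i=1}^kg(x_i,S^R_{x_i})$, where the sum is over ordered $k$-tuples of
distinct leaders. For each $k\geq1$,
\begin{equation}\label{eq:moments}
\lim_{R\to\infty}\limsup_{\eps\to0}\bigl|J_k-I_T(g)^k\bigr|=0 .
\end{equation}
Consequently,
\begin{equation}\label{eq:gen}
\lim_{R\to\infty}\limsup_{\eps\to0}
\Bigl|\E_z\prod_{x\ \mathrm{leader}}\bigl(1-g(x,S^R_x)\bigr)-e^{-I_T(g)}\Bigr|=0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\gamma$ so that Lemma~\ref{lem:group} holds for all sizes up to $k$. The multivariate
Mecke formula \cite[Chapter 4]{LP} expresses $J_k$ as an integral over
$(x_1,\dots,x_k)\in M^k$. Its integrand is at most
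\[
T^k\ell^{-dk}\,\p_z[x_1,\dots,x_k\in U],
\]
and it vanishes unless the points are more than $R\ell$ apart. Split the integral according to
the partition of the points into groups. The upper bound in Theorem~\ref{thm:rn} is a product
over groups. After integration, a singleton contributes a factor at most $C$. By
Lemma~\ref{lem:group}, any larger group contributes a factor at most $C(e^{-cR}+\eps^c)$. So
the tuples that have a group of size at least two contribute at most $CT^k(e^{-cR}+\eps^c)$.

For the other tuples the balls $B(x_i,R\ell)$ are disjoint, and the integrand is exactly
\begin{equation}\label{eq:integrand}
\ell^{-dk}\,\E_z\prod_{i=1}^k\one_{\{x_i\in U\}}\,g(x_i,S^R_{x_i})\,\psi(v_i),
\qquad v_i=\ell^{-d}\vol\bigl(U\cap B(x_i,R\ell)\bigr).
\end{equation}
Here $v_i=|S^R_{x_i}|+o(1)$ uniformly. The expression \eqref{eq:integrand} is at most $CT^k$
times the density of $\Lambda_{\eps,t}^{\otimes k}$. By Lemma~\ref{lem:lambda}, the tuples that
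violate the hypotheses of Lemma~\ref{lem:local} thus contribute $o(1)$. For the rest,
Lemma~\ref{lem:local} shows that \eqref{eq:integrand} equals
\[
\Bigl(\prod_i\ell^{-d}e^{-s(x_i)}\Bigr)\Bigl(\prod_i\Psi_R(x_i)+o(1)\Bigr),\qquad
\Psi_R(x)=\E\bigl[g(x,Z\cap B_R)\,\psi(|Z\cap B_R|)\bigr].
\]
The error is uniform, because that lemma applies to arbitrary sequences of tuples, $M$ is
compact and $\Psi_R$ is continuous. By \eqref{eq:Lambda}, this part of the integral tends to
$(\beta^{-1}\int\Psi_R\,d\Lambda)^k$. As $Z$ is bounded, the last quantity tends to $I_T(g)^k$
when $R\to\infty$. This proves \eqref{eq:moments}.

By the Bonferroni inequalities, the expectation in \eqref{eq:gen} lies between any two
consecutive partial sums of $\sum_{k\geq0}(-1)^kJ_k/k!$, where $J_0=1$. Apply
\eqref{eq:moments} to a fixed number of terms, and then let that number tend to infinity.
\end{proof}

\subsection{From clumps to components}

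\begin{proof}[Proof of Theorem \ref{thm:main}]
We may take $x_O$ to be the point of $\CP$ in $O$ with the smallest label, since given $X$
these points are uniform and independent. Fix $\eta\in(0,1]$, $T>0$ and $R>2$, and let
\[
U^\pm=U_{\eps\pm\eta\ell}(t),\qquad\text{so that}\qquad U^+\subset U\subset U^- .
\]
By Lemma~\ref{lem:lambda}, $\Lambda_{\eps+\eta'\ell,t}\to e^{-\eta'}\Lambda$ whenever
$|\eta'|\leq2$. Lemmas~\ref{lem:group}--\ref{lem:leaders} therefore apply at these radii too.
The change of radius multiplies $\ell$ by $1+o(1)$. Such a factor has no effect on the
statements or proofs of the three lemmas, so we keep the same $\ell$ and the same $\CP$ for all
radii. We now discard three events. The constants below do not depend on $\eta$, $T$ or $R$.

Let $\mathcal E_1$ be the event that $U^-$ contains two points whose distance lies in
$[R\ell,\eps]$. On this event, $U_{\eps-2\ell}(t)$ contains the balls of radius $\ell$ about
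both points. By Theorem~\ref{thm:rn} and Lemma~\ref{lem:group},
\begin{equation}\label{eq:E1}
\p_z[\mathcal E_1]\leq C\ell^{-2d}\iint\one_{\{(R-2)\ell\leq\rho(x,y)\leq2\eps\}}\,
\p_z[x,y\in U_{\eps-2\ell}(t)]\,dx\,dy\leq Ce^{-cR}+o(1).
\end{equation}
Take $\eps$ so small that $2R\ell<\eps$. Off $\mathcal E_1$, the relation $\rho(x,y)<R\ell$ is
an equivalence relation on $U^-$. We call its classes \emph{clumps}. Distinct clumps are at
distance at least $\eps$. If $U'$ is any of $U^+,U,U^-$, then a clump contains exactly one
leader of $U'$ when it contains a sample point lying in $U'$, and none otherwise.

Let $\mathcal E_2$ be the event that $\mathcal E_1$ fails and some clump meets $U$ but contains
no sample point. A clump that meets $U$ contains a ball of radius $\eta\ell$. Hence there are at
most $C(\eta\ell)^{-d}\vol(U^-)$ such clumps. Given $X$, each is missed by the sample with
probability at most $e^{-cT\eta^d}$. Since $\E_z\vol(U^-)\leq C\ell^d$,
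\begin{equation}\label{eq:E2}
\p_z[\mathcal E_2]\leq C\eta^{-d}e^{-cT\eta^d}.
\end{equation}

Let $N^\pm$ be the number of leaders of $U^\pm$. Off $\mathcal E_1$ we have $N^+\leq N^-$. Let
$\mathcal E_3$ be the event that $\mathcal E_1$ fails and $N^+<N^-$. Then
\[
\p_z[\mathcal E_3]\leq\E_z[N^--N^+;\mathcal E_1^c]
\leq\E_zN^--\E_zN^++\bigl(\E_z[(N^+)^2]\,\p_z[\mathcal E_1]\bigr)^{1/2}.
\]
Apply \eqref{eq:moments} with $g=1$ and $k=1,2$, together with \eqref{eq:IT} and
\eqref{eq:E1}. This gives
\begin{equation}\label{eq:E3}
\limsup_{R\to\infty}\limsup_{\eps\to0}\p_z[\mathcal E_3]\leq(e^\eta-e^{-\eta})\,|\Lambda| .
\end{equation}

Suppose that none of the three events occurs, and let $Q$ be a clump that meets $U$. It
contains a sample point because $\mathcal E_2$ fails. It then contains a sample point
$x\in U^+$ because $\mathcal E_3$ fails. We claim that $Q\cap U$ is connected.

Let $y\in Q\cap U$, and let $(y_r)_{0\leq r\leq1}$ be the minimizing geodesic from $x$ to $y$.
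Its length is less than $R\ell$. Let $a\in X[0,t]$. If $\rho(a,x)\geq2\eps$, then
$\rho(a,y_r)>\eps$ by the triangle inequality. Otherwise the geodesic lies in $B(a,3\eps)$,
where $\rho(a,\cdot)^2$ is smooth with Hessian at most $C$. In that case
\begin{align*}
\rho(a,y_r)^2&\geq(1-r)\rho(a,x)^2+r\rho(a,y)^2-Cr(1-r)R^2\ell^2\\
&>\eps^2+(1-r)\bigl(2\eta\eps\ell-CR^2\ell^2\bigr)\geq\eps^2
\end{align*}
for small $\eps$, since $\ell/\eps\to0$. So the geodesic stays in $U$, and hence in $Q\cap U$.
This proves the claim.

The components of $U$ are therefore exactly the nonempty sets $Q\cap U$. Each component $O$
contains exactly one leader of $U$, namely $x_O$, and $S_O=S^R_{x_O}$. It follows that
\[
\Bigl|\E_z\prod_O\bigl(1-g(x_O,S_O)\bigr)
-\E_z\prod_{x\ \mathrm{leader}}\bigl(1-g(x,S^R_x)\bigr)\Bigr|
\leq\p_z[\mathcal E_1]+\p_z[\mathcal E_2]+\p_z[\mathcal E_3].
\]
Let $\eps\to0$, then $R\to\infty$, then $T\to\infty$, and finally $\eta\to0$. The right side
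vanishes by \eqref{eq:E1}--\eqref{eq:E3}, and the theorem follows from \eqref{eq:gen} and
\eqref{eq:IT}.
\end{proof}

\section{Further questions}\label{sec:questions}

(1) What happens for reflecting Brownian motion in a bounded smooth domain? A ball centred on
the boundary is hit at about half the rate of an interior ball, so we expect the last components
to lie along the boundary.

(2) Our proof gives no rate in Theorem~\ref{thm:bm}. Is the error of order $(\log L)/L$, and can
it be reduced by a better centring?

(3) Suppose the round brush is replaced by a convex body. We expect the limiting cells to come
from an anisotropic hyperplane process, whose directional measure is given by the first variation
of capacity \cite{Jer}.

(4) Goodman and den Hollander \cite{GH} also consider the largest volume and the smallest
Dirichlet eigenvalue of a hole in a thin Wiener sausage. These depend on the entire shape of the
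hole. What are their limit laws?

\end{document}
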